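# Efficient class field towers and explicit even unimodular lattices of linear minimum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite unramified tower of totally real number fields, with steps of degree 2 or 3, whose member of degree $n$ is computed deterministically in time $(\log n)^{O(1)}$. These fields have constant root discriminant. The best previous efficient construction, due to Bleher and Chinburg, gives root discriminant $O(n^\varepsilon)$. We deduce a deterministic polynomial-time construction of even unimodular lattices with minimum at least $cn$, in every dimension $n$ divisible by 8. This matches the non-constructive Conway–Thompson bound up to the constant. We also obtain explicit families of $n^{\Omega(n^2)}$ non-isometric even unimodular lattices with minimum at least $n^{1-\varepsilon}$. All results are unconditional.

## 1. Introduction

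Write $\mu(L)$ for the least value of $(x,x)$ on the nonzero vectors of a lattice $L$. Write $\operatorname{rd}(K)=|\operatorname{disc}K|^{1/[K:\mathbb Q]}$ for the root discriminant of a number field $K$.

### Previous results

The even unimodular Barnes–Wall lattices of rank $n$ have $\mu=\sqrt{n/2}$. Griess [Gr] characterized them and introduced the Ypsilanti lattices. His aim was an explicit family with minimum of order $\sqrt n$ and size comparable to the Siegel mass. The mass formula promises much larger minima: Conway and Thompson used it to show that unimodular lattices with $\mu\ge(1+o(1))\,n/(2\pi e)$ exist [MH, Ch. II, §9]. Linear growth is best possible by Minkowski's theorem. Their proof exhibits no lattice.

Lattices with Hermite invariant of order $n$ can be constructed from codes and curves [LT], but these are not unimodular. For the related class of symplectic lattices there is a randomized construction with linear minimum [BXRS].

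Ideals in number fields of bounded root discriminant give lattices that are dense and have dense duals. Such fields exist in arbitrarily large degree by the theorem of Golod and Shafarevich [GS]. The difficulty is to compute them. Peikert and Rosen [PR] asked for an efficient construction of fields with small root discriminant.

Bleher and Chinburg [BC] call a construction *efficient* if it produces polynomials whose roots generate $K$ in time polynomial in $\log[K:\mathbb Q]$. For each $\varepsilon>0$ they give one with $\operatorname{rd}(K)=O([K:\mathbb Q]^\varepsilon)$. They note that they know no efficient construction of the fields in a class field tower.

### New results

**Theorem A.** Fix a finite set $P$ of primes, possibly empty. There are a constant $R$, a totally real field $K_0$ of degree 12, and algebraic integers $\theta_1,\theta_2,\dots$ such that the fields $K_i=K_0(\theta_1,\dots,\theta_i)$ have the following properties.

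1. $[K_i:K_{i-1}]\in\{2,3\}$.
2. $K_i$ is totally real and unramified over $K_0$, and every prime in $P$ splits completely in $K_i$. In particular, $\operatorname{rd}(K_i)=\operatorname{rd}(K_0)$.
3. $\theta_i$ has degree $O(\log(i+1))$ over $\mathbb Q$, and all its conjugates lie in $[-R,R]$.
4. A deterministic algorithm computes the minimal polynomials of all $\theta_j$ with $j\le i$, over $\mathbb Q$ and over $K_{j-1}$, in time $i^{O(1)}=(\log[K_i:\mathbb Q])^{O(1)}$.
5. A deterministic algorithm computes an integral basis of $K_i$ and its multiplication table in time $[K_i:\mathbb Q]^{O(1)}$.

The relative minimal polynomials in (4) have short descriptions because their coefficients lie in a subfield of degree $O(\log(i+1))$. Adjoining all conjugates of the $\theta_j$ gives Galois fields with the same root discriminant. Thus $O(n^\varepsilon)$ is replaced by a constant, with the notion of efficiency used in [BC].

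**Theorem B.** There are an absolute constant $c>0$ and a deterministic algorithm that, given $n\ge1$, computes in time $n^{O(1)}$ the Gram matrix of a positive definite integral unimodular lattice $\Lambda$ of rank $n$ with
$$\mu(\Lambda)\ge cn.$$
If $8\mid n$, the lattice is even.

To my knowledge, no deterministic polynomial-time construction of unimodular lattices with linear minimum was known, even along a subsequence of dimensions.

Equipped with the form $(x,y')-(y,x')$, the lattice $\Lambda\perp\Lambda$ is symplectic. So Theorem B also derandomizes, up to the constant, the construction of symplectic lattices used in [BXRS] to obtain good GKP quantum codes.

**Theorem C.** Let $8\mid n$, and let $p\le\sqrt n$ be an odd prime. To each alternating $\frac n2\times\frac n2$ matrix $A$ over $\mathbb F_p$ one can assign, in deterministic polynomial time, an even unimodular lattice $\Lambda_A$ of rank $n$ with $\mu(\Lambda_A)\ge cn/p$. Each isometry class arises from at most $2^{3n^2}$ matrices.

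Consequently, for fixed $\frac12\le\alpha<1$, there are explicit families with $\mu\ge n^\alpha$ for which the base-2 logarithm of the number of isometry classes is at least
$$\frac{1-\alpha}{8}\,n^2\log_2n-O(n^2).$$

The corresponding logarithm for all even unimodular lattices of rank $n$ is $(\frac14+o(1))n^2\log_2n$. Section 6 compares Theorem C with the count stated in [Gr], which needs a correction.

The constants and running-time exponents are effective but poor. We make no attempt to approach $c=1/(2\pi e)$.

### The idea

We use a Golod–Shafarevich tower only up to a field $F$ of degree $m\asymp\log\log n$, where exhaustive search is affordable. Suitably chosen split primes force $F$ to have at least $2^m-1$ cubic extensions with controlled ramification and distinct quadratic resolvents. Distinct resolvents make these extensions independent. Their compositum therefore has degree doubly exponential in $m$, while finding them takes time only singly exponential in $m$.

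The use of split primes to force linear growth of class group ranks goes back to Iwasawa and, in class field towers, to Hajir [Ha].

## 2. Searching for small extensions

For an algebraic number $x$, let $\|x\|$ be its *house*, the largest absolute value of a conjugate. For a number field $E$, put
$$X(E,B)=\{x\in\mathcal O_E:\|x\|\le B\}.$$

### Standard algorithms

We use the following deterministic algorithms; see [Le].

* Linear algebra over $\mathbb Q$ and $\mathbb Z$, LLL reduction, and factoring polynomials over number fields take polynomial time.
* Given an order and a list of primes containing all those at which it is not maximal, the ring of integers can be computed in polynomial time [BL].
* Given $\mathcal O_E$ and a prime $q$, the ideal $q\mathcal O_E$ can be factored in time polynomial in $q$ and the input size.

One can also decide whether $\|x\|\le B$ in polynomial time, for an integer $B$. Indeed, $\|x\|^2$ is the largest real root of the polynomial whose roots are all products of two conjugates of $x$, so Sturm's theorem applies.

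Every field we compute is obtained from a fixed field by successively adjoining algebraic integers of bounded house and relative degree 2 or 3. We always use the resulting monomial $\mathbb Q$-basis, and store rings and ideals in Hermite normal form relative to it. In degree $n$ the basis elements have house $n^{O(1)}$. By Cramer's rule for the trace form, an algebraic integer of house $H$ has coordinates of bit length polynomial in $n$ and $\log H$. Thus representations remain of polynomial size as we climb a tower.

**Lemma 2.1.** Let $E$ be a number field of degree $m$.

(a) $X(E,\operatorname{rd}E)$ spans $E$ over $\mathbb Q$.

(b) $|X(E,B)|\le(2B+1)^m$.

*Proof.* The argument for (a) is from [BSTTTZ]. Let $x_1,\dots,x_m\in\mathcal O_E$ attain the successive minima $\lambda_1\le\dots\le\lambda_m$ for the house norm. If $E$ has $r_2$ complex places, Minkowski's second theorem gives
$$\lambda_1\cdots\lambda_m\le(2/\pi)^{r_2}|\operatorname{disc}E|^{1/2}.$$

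Let $\phi:E\to\mathbb Q$ be a linear functional with kernel spanned by $x_1,\dots,x_{m-1}$. The form $\phi(xy)$ is nondegenerate, so there is a permutation $\tau$ with $\phi(x_ix_{\tau(i)})\ne0$ for all $i$. An element of $\mathcal O_E$ outside $\ker\phi$ has house at least $\lambda_m$. Hence $\lambda_i\lambda_{\tau(i)}\ge\lambda_m$. Multiplying over $i$ gives $\lambda_m^m\le|\operatorname{disc}E|$.

For (b), nonzero algebraic integers have house at least 1. The open balls of radius $\frac12$ in $E\otimes\mathbb R$ around the points of $X(E,B)$ are therefore disjoint. They lie in a ball of radius $B+\frac12$, and we compare volumes. ∎

**Lemma 2.2.** Fix a number field $k$ and a positive integer $R$. Suppose we are given a chain of quadratic extensions
$$k=F_0\subset F_1\subset\dots\subset F_j=F,$$
each generated by an algebraic integer of house at most $R$. Let $m=[F:\mathbb Q]$.

In time $2^{O(m)}$ one can list all monic irreducible $g\in\mathcal O_F[x]$ of degree 2 or 3 whose roots have house at most $R$, together with the rings of integers of the fields $F[x]/(g)$. Every extension of $F$ of degree 2 or 3 with root discriminant at most $R$ occurs in this list.

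*Proof.* By Lemma 2.1(a), such an extension contains an algebraic integer outside $F$ of house at most $R$. This element generates the extension, since the degree is prime. That proves the last assertion.

All the polynomials to be listed have coefficients in $X(F,B)$, where $B=3R^3$. We compute this set recursively.

Write $F_i=F_{i-1}(\theta)$, let $\sigma$ be the nontrivial automorphism over $F_{i-1}$, and put $\delta=\theta-\sigma\theta$. If $x\in X(F_i,H)$, then
$$u=x+\sigma x,\qquad v=\delta(x-\sigma x)$$
belong to $X(F_{i-1},4RH)$, and $x=(u+v/\delta)/2$. We can therefore compute $X(F_i,H)$ by running through these pairs $(u,v)$ and testing integrality and house.

Put $B_i=(4R)^{j-i}B$. The set $X(k,B_0)$ can be listed directly, since $k$ is fixed and $B_0=m^{O(1)}$. By Lemma 2.1(b), the number of pairs used to compute $X(F_i,B_i)$ is at most
$$(2B_{i-1}+1)^{m2^{i-j}}=\exp\!\big(O((j-i+1)2^{i-j}m)\big)=2^{O(m)}.$$
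Thus $X(F,B)$ is computed in time $2^{O(m)}$. There are $2^{O(m)}$ monic quadratics and cubics with coefficients in it. We test each for irreducibility and for the house of a root.

For a listed $g$ with root $\theta$, the order $\mathcal O_F[\theta]$ is maximal at every prime not dividing $N_{F/\mathbb Q}(\operatorname{disc}g)$. Moreover,
$$0<|N_{F/\mathbb Q}(\operatorname{disc}g)|\le(2R)^{6m}.\tag{1}$$
We factor this integer by trial division and compute the ring of integers. The rings $\mathcal O_{F_i}$ are obtained successively in the same way. ∎

## 3. Fields with exponentially many cubic extensions

### The fixed data

Put $s=|P|$, and make the following choices once and for all.

* Let $S_3$ consist of $s+2$ primes $\ell\notin P$ such that $\ell\equiv1\pmod3$ and every $p\in P$ is a cube modulo $\ell$. Let $b$ be their product.
* Let $S_2$ consist of $2s+4$ primes outside $S_3$, each congruent to 1 modulo $8\prod_{p\in P}p$. Let $a$ be their product.
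* Put $T=P\cup S_2\cup S_3$. Let $D$ be a product of $2|T|+7$ distinct primes, each congruent to 1 modulo $8\prod_{p\in T}p$.

Such primes exist by Chebotarev's theorem and can be found by a finite search.

Take a cubic Dirichlet character modulo each $\ell\in S_3$. Their product defines a cyclic cubic field $C_0$ of conductor $b$, in which all primes of $P$ split. Put
$$k=\mathbb Q(\sqrt D),\qquad K_0=C_0(\sqrt D,\sqrt a),\qquad \rho=(Da)^{1/2}b^{2/3}.$$

Call a number field **admissible** if:

* it is totally real, and every prime of $P$ splits completely in it;
* it is unramified over $\mathbb Q$ outside $Dab$;
* its ramification indices over $\mathbb Q$ divide 2 at primes dividing $Da$, and divide 3 at primes dividing $b$.

All this ramification is tame. Subfields and conjugates of admissible fields are admissible. So are composita, by Abhyankar's lemma. An admissible field has root discriminant at most $\rho$.

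The field $K_0$ is admissible, has degree 12, and attains all the permitted ramification indices. Hence
$$\text{every admissible field containing }K_0\text{ is unramified over }K_0,\tag{2}$$
and its root discriminant is exactly $\rho$.

Call $F$ a **base field** if it is admissible, every prime of $T$ splits completely in it, and it is obtained from $k$ by a chain of quadratic extensions. In particular, $k$ is a base field.

**Lemma 3.1.** Every base field has a quadratic extension that is a base field.

*Proof.* For a pro-2 group, let $d$ and $r$ denote its generator rank and relation rank. We use two classical theorems [GS, Ro].

* The Galois group of the maximal totally real unramified pro-2 extension of $k$ satisfies $r-d\le\dim_{\mathbb F_2}(\mathcal O_k^\times/\mathcal O_k^{\times2})=2$.
* A nontrivial finite 2-group satisfies $r>d^2/4$.

Let $\Omega/k$ be the largest subextension of this pro-2 extension in which the $2|T|$ primes above $T$ split completely. Its Galois group is obtained by imposing $2|T|$ further relations. It therefore satisfies $r-d\le2|T|+2$.

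The field $\Omega$ contains $\sqrt\ell$ for every prime $\ell\mid D$, so $d\ge2|T|+6$. Thus
$$d^2/4-d\ge(|T|+3)(|T|+1)>2|T|+2,$$
and $\Omega/k$ is infinite.

Now let $F$ be a base field. Its Galois closure over $k$ is a totally real unramified 2-extension in which $T$ splits completely. Hence $F\subset\Omega$. The nontrivial pro-2 group $\operatorname{Gal}(\Omega/F)$ has an open subgroup of index 2, whose fixed field is the required extension. ∎

**Proposition 3.2.** A base field $F$ of degree $m$ has at least $2^m-1$ admissible cubic extensions whose discriminants represent distinct nontrivial classes in $F^\times/F^{\times2}$.

*Proof.* Let $E$ be totally real, $f$ a positive integer, and $\Sigma$ a finite set of rational primes not dividing $f$. Let $A(E,f,\Sigma)$ be the ray class group modulo $f$, with no real places in the modulus, divided by the classes of the primes above $\Sigma$.

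By class field theory, this is the Galois group of a totally real abelian extension of $E$, unramified outside $f$, in which the primes above $\Sigma$ split completely. There is an exact sequence
$$\mathcal O_{E,\Sigma}^\times\longrightarrow(\mathcal O_E/f)^\times\longrightarrow A(E,f,\Sigma),\tag{3}$$
whose first term is the group of $\Sigma$-units. If $\Sigma$ splits completely in $E$, Dirichlet's unit theorem gives
$$\mathcal O_{E,\Sigma}^\times\cong\{\pm1\}\times\mathbb Z^{(1+|\Sigma|)[E:\mathbb Q]-1}.\tag{4}$$

*Step 1: quadratic extensions.* Apply (3) to $(F,a,P\cup S_3)$. The middle group has 2-rank $(2s+4)m$. By (4), the first group is generated by $(2s+3)m$ elements. Hence $A(F,a,P\cup S_3)$ has 2-rank at least $m$.

We obtain at least $2^m-1$ quadratic extensions $E/F$. Each is admissible, and all primes of $P\cup S_3$ split completely in it.

*Step 2: a cubic extension for each $E$.* Let $\sigma$ generate $\operatorname{Gal}(E/F)$. Apply (3) to $(E,b,P)$, tensor with $\mathbb Z_3$, and take the $(-1)$-eigenspaces of $\sigma$. These operations preserve exactness.

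Since $S_3$ splits completely in $E$, the group $(\mathcal O_E/b)^\times$ is a product of two copies of $(\mathcal O_F/b)^\times$ interchanged by $\sigma$. The middle eigenspace therefore has 3-rank $(s+2)m$. By (4), applied to $E$ and $F$, the first eigenspace is a free $\mathbb Z_3$-module of rank
$$\big(2(s+1)m-1\big)-\big((s+1)m-1\big)=(s+1)m.$$
Thus the last eigenspace is nonzero, and $A(E,b,P)$ has a quotient of order 3 on which $\sigma$ acts by inversion.

The corresponding cyclic cubic extension $M/E$ is Galois over $F$, with group the symmetric group $\mathfrak S_3$. It is admissible: $M/E$ ramifies only above $b$, where $E/\mathbb Q$ is unramified, and the reality and splitting conditions hold by construction.

A cubic subextension of $M/F$ is therefore admissible, and the square root of its discriminant generates $E$ over $F$. Distinct fields $E$ give distinct nontrivial square classes. ∎

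**Lemma 3.3.** Let $F$ be a number field, let $a\in F^\times$, and let $g,g_0,\dots,g_t$ be irreducible cubics over $F$. Suppose that the class of $\operatorname{disc}g$ in $F^\times/F^{\times2}$ is nontrivial and differs from that of every $\operatorname{disc}g_j$. Then $g$ is irreducible over the splitting field $M$ of $(x^2-a)g_0\cdots g_t$.

*Proof.* The group $G=\operatorname{Gal}(M/F)$ embeds in $\{\pm1\}\times\mathfrak S_3^{t+1}$. Its Sylow 3-subgroup $V$ is normal. As a $G$-module, $V$ embeds in $\bigoplus_j\mathbb F_3(\chi_j)$, where $\chi_j$ is the sign character on the roots of $g_j$.

If $g$ were reducible over $M$, it would have a root in $M$ and hence split there. The resulting surjection $G\to\mathfrak S_3$ would map $V$ equivariantly onto the subgroup of order 3. As a $G$-module this subgroup is $\mathbb F_3(\chi)$, where $\chi$ is the sign character of $g$. By the Jordan–Hölder theorem, $\chi=\chi_j$ for some $j$. This contradicts the hypothesis on discriminants. ∎

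## 4. The tower

### Proof of Theorem A

Choose a monic cubic $g_0\in\mathbb Z[x]$ with a root $\eta_0$ generating $C_0$. Fix an integer $R\ge\max(\rho,\|\eta_0\|)$.

The algorithm maintains a base field $F$ of degree $m$, and irreducible cubics $g_0,\dots,g_t$ over $F$ with roots $\eta_0,\dots,\eta_t$. These data describe the current field
$$K=F(\sqrt a,\eta_0,\dots,\eta_t).$$
Initially $F=k$, $t=0$ and $K=K_0$. The algorithm does no arithmetic in $K$ itself.

At each step, compute the list of Lemma 2.2 for $F$, in a fixed order, and proceed as follows.

> **Cubic step.** If $t<2^m-1$, take the first cubic in the list that defines an admissible field and whose discriminant class in $F^\times/F^{\times2}$ is nontrivial and different from those of $g_1,\dots,g_t$. Call it $g_{t+1}$, adjoin a root, and increase $t$ by one.
>
> **Quadratic step.** Otherwise, take the first quadratic in the list that defines a base field $F'$. Adjoin a root and replace $F$ by $F'$.

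Let $\theta_i$ be the root adjoined at step $i$.

*Every step is possible.* This follows from Proposition 3.2, Lemma 3.1 and the last assertion of Lemma 2.2. In a cubic step at most $t$ nontrivial classes are forbidden. In a quadratic step the earlier cubics remain irreducible.

*Degrees.* We prove by induction that $[K:F]=2\cdot3^{t+1}$.

A cubic step has degree 3 over $K$ by Lemma 3.3; note that $\operatorname{disc}g_0$ is a square.

In a quadratic step, $\sqrt a\notin F'$ because the primes of $S_2$ split in $F'$. Thus $[F'(\sqrt a):F]=4$. Since $4\nmid[K:F]$, the field $F'$ is not contained in $K$. So the step has degree 2 over $K$, and $[KF':F']=[K:F]$. This proves assertion 1. It also shows that the chosen polynomial is always the minimal polynomial of $\theta_i$ over $K_{i-1}$.

*Ramification.* Each $K_i$ is a compositum of admissible fields. Assertion 2 follows from (2).

*Size of the generators.* If the current base field has degree $m>2$, the algorithm has left a base field of degree $m/2$, so $t\ge2^{m/2}-1$. Throughout the first $i$ steps, therefore,
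$$m\le\max\{2,\ 2\log_2(i+1)\}.\tag{5}$$
The element $\theta_i$ is totally real, has house at most $R$, and has degree at most $3m$. This proves assertion 3.

*Running time.* A step examines $2^{O(m)}$ fields of degree at most $3m$, whose rings of integers are known. To test admissibility and splitting, we compute the discriminant, check that the trace form is positive definite, and factor a fixed finite set of rational primes. Comparing discriminant classes takes at most $t+1$ tests for being a square in $F$. Minimal polynomials over $\mathbb Q$ are found by linear algebra.

A step thus takes time $(t+1)2^{O(m)}$, which is $i^{O(1)}$ by (5). This proves assertion 4.

Finally, compute $\mathcal O_{K_j}$ successively from the order $\mathcal O_{K_{j-1}}[\theta_j]$. Its relative discriminant is the discriminant of the polynomial chosen at step $j$. It is therefore maximal away from the primes dividing the integer in (1), which has already been factored. Each step takes time polynomial in $[K_j:\mathbb Q]$. This proves assertion 5. ∎

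We need one more property of the tower. The field $K_i$ lies in a Galois extension of the current base field whose group has exponent dividing 6. By (5), with $n=[K_i:\mathbb Q]$,
$$\text{every unramified prime of }K_i\text{ has residue degree at most }6m=O(\log n).\tag{6}$$

### A variant with a small constant

If we allow time polynomial in the degree, square roots alone suffice. We then get a modest constant and a basis of short elements. This variant is not used later.

**Proposition 4.1.** Given $n=20\cdot2^j$, one can compute in deterministic time $n^{O(1)}$ a field $K$ of degree $n$ with $\operatorname{rd}(K)<370$, its ring of integers, and a $\mathbb Q$-basis of algebraic integers of house at most 370.

*Proof.* Martinet [Ma] gives a totally complex field of degree 20 and root discriminant less than $92.37$ with an infinite 2-class field tower. As in Lemma 3.1, any chain of unramified quadratic extensions of this field can be continued. Using Lemma 2.2 with $R=370$, climb such a chain to the first field $F$ whose degree $m$ satisfies $m2^{m/2}\ge n$. Then $m\le n$ and $m=O(\log n)$.

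The characters of $F$ of order at most 2 and conductor dividing 4 form a group. It has order at least $2^{m/2}$, because it contains the characters of the extensions $F(\sqrt u)$ with $u\in\mathcal O_F^\times$. By the conductor–discriminant formula, every compositum of the corresponding quadratic extensions has root discriminant at most $4\operatorname{rd}(F)<370$.

Lemma 2.2 lists these quadratic extensions, which we recognize by their relative discriminants. Adjoin them one at a time, discarding those already contained in the compositum, until the degree is $n$. Compute the ring of integers as above.

The resulting field is spanned over $\mathbb Q$ by $F$ and its quadratic subextensions over $F$. By Lemma 2.1(a), each of these is spanned by its algebraic integers of house at most 370. The search in Lemma 2.2 has found all these integers, so we can select a basis from them. ∎

## 5. Unimodular lattices in every dimension

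We use Theorem A with $P=\varnothing$.

### The degrees of the tower

We first put a standard ideal lattice structure on each $K_i$; compare [Ba].

Every prime factor of $Da$ is congruent to 1 modulo 4, so $Da=u^2+4v^2$ with $u$ odd. The symmetric integer matrix
$$\begin{pmatrix}(1+u)/2&v\\v&(1-u)/2\end{pmatrix}$$
has the same minimal polynomial as $(1+\sqrt{Da})/2$. It identifies $\mathbb Z^2$ with a fractional ideal $\mathfrak a$ of $\mathbb Q(\sqrt{Da})$.

Because the action is self-adjoint, the standard inner product becomes $\operatorname{Tr}(\beta xy)$ for some $\beta\in\mathbb Q(\sqrt{Da})$. Positive definiteness makes $\beta$ totally positive, and self-duality gives $\beta\mathfrak a^2=(\sqrt{Da})^{-1}$.

Let $K=K_i$ have degree $n$, and let $\mathfrak b$ be the product of its primes above $b$. Since the ramification is tame, the different of $K$ is $\mathfrak d=\sqrt{Da}\,\mathfrak b^2$. Put
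$$L=\mathfrak a\mathfrak b^{-1}\mathcal O_K,\qquad (x,y)=\operatorname{Tr}_{K/\mathbb Q}(\beta xy).$$
Then $\beta L^2=\mathfrak d^{-1}$, so $L$ is a positive definite integral unimodular lattice. By Theorem A it is computable in time $n^{O(1)}$.

For any nonzero integral ideal $\mathfrak q$ and any nonzero $x\in\mathfrak q^{-1}L$, the inequality of arithmetic and geometric means gives
$$(x,x)\ge n\,N_{K/\mathbb Q}(\beta x^2)^{1/n}\ge\frac n\rho\,N(\mathfrak q)^{-2/n}.\tag{7}$$
In particular, $\mu(L)\ge n/\rho$.

### Filling the gaps

Adding an orthogonal summand of small rank would destroy the minimum. We instead use a version of Kneser's neighbour construction in which the glue lies inside a fractional ideal, so that (7) still applies.

**Lemma 5.1.** Let $K$, $L$ and $n$ be as above. Let $U$ be an integral unimodular lattice of rank $r$, where $0<r<n$. Let $q$ be an odd prime unramified in $K$, with all residue degrees at most $f$. In time polynomial in $q$ and the input size, one can construct an integral unimodular lattice $L'$ of rank $n+r$ with
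$$\mu(L')\ge\min\Big\{q^2\mu(U),\ \frac n\rho\,q^{-2(r+f)/n}\Big\}.$$

*Proof.* By taking primes above $q$ one at a time, write $q\mathcal O_K=\mathfrak q\mathfrak q'$ with coprime factors and
$$N(\mathfrak q)=q^w,\qquad r<w\le r+f.$$
Multiplication by $\mathcal O_K$ is self-adjoint. Hence $L/qL$ is the orthogonal sum of $\mathfrak qL/qL$ and $W=\mathfrak q'L/qL$. So $W$ is a nondegenerate quadratic space of dimension $w$ over $\mathbb F_q$.

We construct a homomorphism $\phi:U\to\mathfrak q'L$ such that
$$(\phi u,\phi v)\equiv-(u,v)\pmod{q^2}\qquad(u,v\in U).\tag{8}$$

First solve this modulo $q$. Diagonalize $U/qU$, and successively choose mutually orthogonal vectors of $W$ with the required nonzero norms. At each stage the available orthogonal complement is nondegenerate of dimension at least 2. A nondegenerate plane over $\mathbb F_q$ represents every nonzero element, so trying $q^2$ vectors suffices.

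Let $u_1,\dots,u_r$ be a basis of $U$, and lift their images to $x_1,\dots,x_r\in\mathfrak q'L$. These vectors are independent modulo $qL$. Write
$$(x_i,x_j)+(u_i,u_j)=qe_{ij}.$$
Since $L$ is unimodular, we can find $y_i\in L$ with $2(y_i,x_j)\equiv-e_{ij}\pmod q$ for all $j$. Then $\phi(u_i)=x_i+qy_i$ lies in $\mathfrak q'L$ and satisfies (8).

Put
$$L_1=\{x\in L:(x,\phi U)\subset q\mathbb Z\},$$
a sublattice of index $q^r$. In the orthogonal sum of $L\otimes\mathbb R$ and $U\otimes\mathbb R$, define
$$L'=\Big\{\Big(x+\frac{\phi u}{q}\Big)\oplus\frac uq\ :\ x\in L_1,\ u\in U\Big\}.$$
This lattice is integral by (8) and the definition of $L_1$. Its covolume is $q^r\cdot q^{-r}=1$.

Consider a nonzero vector of $L'$. Its first component lies in $\mathfrak q^{-1}L$. If that component is nonzero, (7) gives the second bound in the lemma.

If it is zero, then $\phi u\in qL_1$. Hence $(\phi u,\phi v)\equiv0\pmod{q^2}$ for all $v\in U$. By (8) and unimodularity, $u\in q^2U$. The vector then lies in $qU$ and has norm at least $q^2\mu(U)$. ∎

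### Proof of Theorem B

We construct recursively an integral unimodular lattice of each rank $N$ with minimum at least $c_0N$. The constant $c_0\le1/12$ is fixed below. For $N<12$, take $\mathbb Z^N$.

For $N\ge12$, choose a degree $n$ of the tower with $n\le N<3n$. Write $N=hn+r$ with $h\in\{1,2\}$ and $0\le r<n$. If $r=0$, take $h$ orthogonal copies of $L$. Their minimum is at least $N/(3\rho)$.

If $r>0$, construct $U$ of rank $r$ with $\mu(U)\ge c_0r$. Let $q$ be the least prime with $q\ge\sqrt{N/r}$ and $q\nmid2Dab$. Then
$$q^2\mu(U)\ge c_0N.$$
Only a fixed finite set of primes is excluded, so Bertrand's postulate gives $q^2\le Cn/r$ for an absolute constant $C$. By (6), we may take $f=O(\log n)$. Consequently
$$\frac{2(r+f)}n\log q\le\frac rn\log\frac{Cn}r+\frac fn\log(Cn)\le\kappa$$
for an absolute constant $\kappa$ independent of $c_0$.

Apply Lemma 5.1, and add an orthogonal copy of $L$ if $h=2$. The result has rank $N$ and minimum at least
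$$\min\{c_0N,\ e^{-\kappa}N/(3\rho)\}.$$
The induction therefore works with $c_0=\min\{1/12,\ e^{-\kappa}/(3\rho)\}$.

Since $r<N/2$, there are $O(\log N)$ recursive calls. We LLL-reduce the basis after each call. A reduced basis of an integral unimodular lattice of rank $N$ has Gram entries of bit length $O(N^2)$. The total running time is therefore polynomial.

Finally, suppose that $8\mid N$ and that the lattice $M$ just constructed is odd. By linear algebra modulo 2, find $z\in M$ with $(z,x)\equiv(x,x)\pmod2$ for all $x\in M$. Van der Blij's congruence [MH, Ch. II, §5] gives $(z,z)\equiv N\equiv0\pmod8$.

Let $M_0$ be the even sublattice of $M$, which has index 2. Then $z\in M_0$, and $z/2\notin M$ because $M$ is odd. Hence
$$\Lambda=M_0\cup(z/2+M_0)$$
is a lattice of covolume 1. It is even, since $(x,x)+(z,x)+(z,z)/4$ is even for every $x\in M_0$. It lies in $\frac12M$, so $\mu(\Lambda)\ge c_0N/4$. Theorem B follows with $c=c_0/4$. ∎

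## 6. Large families

We use the polynomial method of Delsarte, Goethals and Seidel, in the form applied to integral lattices in [RS].

**Lemma 6.1.** A positive definite integral lattice of rank $d$ has at most $2^{d+2k}$ vectors of norm $k\ge1$.

*Proof.* For each such vector $v$, the polynomial
$$\prod_{j=-k}^{k-1}\big((v,x)-j\big)$$
is nonzero at $x=v$ and vanishes at every other lattice vector of norm $k$. These polynomials are therefore linearly independent. They lie in a space of dimension $\binom{d+2k}{d}\le2^{d+2k}$. ∎

### Proof of Theorem C

Let $\Lambda$ be the even lattice of rank $n$ from Theorem B. The quadratic space $\Lambda/p\Lambda$ has determinant 1 and dimension divisible by 4, so it is hyperbolic. Compute a basis $e_1,\dots,e_{n/2},f_1,\dots,f_{n/2}$ with
$$(e_i,e_j)=(f_i,f_j)=0,\qquad(e_i,f_j)=\delta_{ij}.$$
This takes polynomial time, because the required isotropic vectors can be found by exhaustive search in subspaces of dimension at most 3.

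For an alternating matrix $A$, let $W_A$ be the span of the vectors $e_i+\sum_jA_{ij}f_j$. The $W_A$ are distinct totally isotropic subspaces of dimension $n/2$. Define
$$\Lambda_A=p^{-1/2}\{x\in\Lambda:x\bmod p\in W_A\}.$$
This lattice is integral and has covolume 1. It is even because $\Lambda$ is even and $p$ is odd. Moreover,
$$p^{1/2}\Lambda\subset\Lambda_A\subset p^{-1/2}\Lambda,\tag{9}$$
so $\mu(\Lambda_A)\ge cn/p$.

Fix $A_0$. For each $A$ with $\Lambda_A\cong\Lambda_{A_0}$, choose an orthogonal map $\gamma$ with $\gamma\Lambda_{A_0}=\Lambda_A$. The map $\gamma$ determines $A$. By (9), $p\gamma\in\operatorname{End}(\Lambda)$.

Since $\Lambda$ is unimodular, $\operatorname{End}(\Lambda)$ is closed under adjoints. It is therefore an integral lattice of rank $n^2$ for the form $\operatorname{tr}(XY^*)$. In this lattice $p\gamma$ has norm $p^2n\le n^2$. By Lemma 6.1 there are at most $2^{3n^2}$ possibilities for $\gamma$, and hence for $A$.

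The family thus contains at least
$$p^{\,n(n-2)/8}\,2^{-3n^2}$$
isometry classes. For fixed $\frac12\le\alpha<1$ and large $n$, choose a prime $p$ between $\frac12cn^{1-\alpha}$ and $cn^{1-\alpha}$. This gives the last assertion. ∎

**Comparison with [Gr].** The arXiv version of [Gr] states that the logarithm of the number of Ypsilanti lattices of rank $n$ has order $n^2\log n$. That count is too large. For a fixed value of the parameter $j$ used there, those lattices are obtained by gluing two copies of a fixed lattice along an isomorphism of $\mathbb F_2$-spaces of dimension $n/4$. There are only $2^{O(n^2)}$ such isomorphisms. The extra logarithm first appears in the corollary counting avoiding maps, and is absent from the proposition on which that corollary rests.

Theorem C supplies families of the kind sought there. For $\alpha=\frac12$, the logarithm of the number of classes is asymptotically at least one quarter of the logarithm of the mass. It remains a positive proportion for every $\alpha<1$.
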